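\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,tikz-cd,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defnA}[thmA]{Definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{const}[thm]{Construction}
\newtheorem{obs}[thm]{Observation}

\newcommand{\hldef}[1]{\emph{#1}}
\newcommand{\Bord}{\mathrm{Bord}}
\newcommand{\Cospan}{\mathrm{Cospan}}
\newcommand{\Disk}{\mathrm{Disk}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Nat}{\mathrm{Nat}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\CAlg}{\mathrm{CAlg}}
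\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Tw}{\mathrm{Tw}}
\newcommand{\Tel}{\mathrm{Tel}}
\newcommand{\MT}{\mathrm{MT}}
\newcommand{\BSO}{\mathrm{BSO}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\TMT}{\mathcal{T}^{\mathrm{MT}}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\DeclareMathOperator*{\colim}{colim}

\title{The stable bordism $\infty$-properad in even dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the localization of the $2n$-dimensional bordism $\infty$-category at connected sum with $S^n\times S^n$, for all $2n\ge 4$. Up to idempotent completion it is an $\infty$-category of cospans, whose objects are tangential $(n-1)$-types equipped with a point in their Madsen--Tillmann space. Hence the topological field theories on which $S^n\times S^n$ acts invertibly, with values in any idempotent complete symmetric monoidal $\infty$-category, are precisely the field theories defined on these homotopy types. This class contains the semisimple theories, and we deduce an analogue of Teleman's formula for the values of such theories on families of manifolds.

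The main geometric ingredient is a theorem about stable mapping class groups, which promotes the homology computation of Galatius--Randal-Williams to an equivalence of spaces.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsubsection*{Historical context}
In the framework of Barkan--Steinebrunner \cite{BS}, a topological field theory with values in a symmetric monoidal $\infty$-category is an algebra over the bordism $\infty$-properad. Its spaces of operations are the moduli spaces $B\Diff_\partial(W)$ of all connected bordisms. From dimension four on these spaces are far from being understood, so one looks for classes of theories that factor through a computable localization of the bordism category. The basic example is due to Galatius--Madsen--Tillmann--Weiss \cite{GMTW}: inverting all bordisms yields the infinite loop space of a Thom spectrum, and this classifies the invertible theories.

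Several results suggest that in dimension $2n$ a much milder localization should be computable. Kreck \cite{Kreck} classified manifolds up to connected sum with copies of $S^n\times S^n$, in terms of their $(n-1)$-type and a bordism class. Galatius--Randal-Williams \cite{GRW} computed the homology of the moduli spaces after the same stabilization. Reutter \cite{Reutter} and Reutter--Schommer-Pries \cite{RSP} showed that $S^n\times S^n$ acts invertibly in every semisimple field theory valued in vector spaces, so that such theories only see Kreck's invariants. For surfaces, Teleman \cite{Teleman} used the invertibility of the handle to classify semisimple theories in families, at the level of complex cohomology.

These results concern path components and homology groups of mapping spaces. In this paper we determine the localization itself, as a symmetric monoidal $\infty$-category.

\subsubsection*{Stable field theories}
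Fix $d=2n\ge4$ and a space $B$ with a map to $\BSO$. We write $\Bord$ for the $d$-dimensional bordism $(\infty,1)$-category of manifolds with a lift of the stable tangent bundle to $B$. This includes oriented, spin, string and stably framed manifolds, possibly with maps to a background space.

\begin{defnA}
A \hldef{handle} is a bordism $(M\times I)\,\sharp\,(S^n\times S^n)$ with a standard structure on the second summand (see Definition~\ref{defn:handle}). Let $\calH$ be the class of handles. A symmetric monoidal functor $Z\colon\Bord\to\calC$ is \hldef{stable} if it inverts all handles.
\end{defnA}

For oriented manifolds this only asks that a single endomorphism of $Z(S^{d-1})$ be invertible (Lemma~\ref{lem:criterion}). The semisimple theories of \cite{Reutter,RSP} are stable. So are the finite homotopy theories of $\pi$-finite $(n-1)$-types with values in a higher semiadditive $\infty$-category \cite{Harpaz}, which need not be semisimple.

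\subsubsection*{Cospans of tangential types}
Every compact manifold $W$ over $B$ has a Moore--Postnikov factorization $W\to\tau W\to B$, where the first map is $n$-connected and the second has $(n-1)$-truncated fibers. A closed $(d-1)$-manifold $M$ also defines a point $[M]\in\Omega^{\infty-1}\MT(\tau M)$. Here $\MT(X)$ is the $d$-dimensional Madsen--Tillmann spectrum of a space $X$ over $\BSO$.

\begin{defnA}
Let $\calT$ be the $\infty$-category of spaces $X\to B$ with $(n-1)$-truncated fibers that receive an $n$-connected map from a finite complex. Let $\TMT$ be the $\infty$-category of pairs $(X,\xi)$ with $X\in\calT$ and $\xi\in\Omega^{\infty-1}\MT(X)$. It has pushouts and is symmetric monoidal under disjoint union.
\end{defnA}

Our main result is the following.

\begin{thmA}[\ref{thm:main}]\label{thmA:main}
The assignment $M\mapsto(\tau M,[M])$ extends to a fully faithful symmetric monoidal functor
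\[
\Bord[\calH^{-1}]\hookrightarrow\Cospan(\TMT),
\]
and every object of the target is a retract of an object in the image. Consequently, for every idempotent complete symmetric monoidal $\infty$-category $\calC$ there is an equivalence
\[
\{\text{stable field theories }\Bord\to\calC\}\simeq\Fun^\otimes(\Cospan(\TMT),\calC).
\]
\end{thmA}

The right side is defined by homotopy theory alone. It is an $\infty$-properad whose spaces of operations are sums of homotopy orbits. For example, the $(0,0)$-ary operations form the space
\[
\coprod_{[X]\text{ connected}}\big(\Omega^\infty\MT(X)\big)_{h\Aut_B(X)}.
\]
On path components this is Kreck's classification, refined by the Euler characteristic.

\subsubsection*{The structure of stable theories}
Theorem~\ref{thmA:main} shows that a stable theory can be evaluated on homotopy types, and that the way it depends on the manifold within a given type is ``invertible''.

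\begin{corA}[\ref{cor:structure}]
Let $Z$ be a stable theory with values in an idempotent complete $\calC$. Every $X\in\calT$ determines an $\bbE_\infty$-algebra $A_X$ in $\calC$, a trace $\varepsilon_X\colon A_X\to\unit$, and a map of $\bbE_\infty$-monoids
\[
u_X\colon\Omega^\infty\MT(X)\longrightarrow\Map_\calC(\unit,A_X).
\]
On the moduli space of closed manifolds with an $n$-connected map to $X$, the theory $Z$ is given by $\varepsilon_X\circ u_X$. Moreover, $Z(S^{d-1})$ is one of the $\bbE_\infty$-algebras $A_X$.
\end{corA}

Rationally this takes the form of Teleman's formula for surfaces. Write $X_d=X\times_{\BSO}\BSO(d)$.

\begin{corA}[\ref{cor:rational}]
Let $R$ be an $\bbE_\infty$-algebra over $\bbQ$ and $Z\colon\Bord\to\Mod_R$ a stable theory. There are cohomology classes $a_X\in A_X^d(X_d)$ such that
\[
Z(E)=\varepsilon_X\big(u_X[W]\cdot\exp(\pi_!a_X)\big)\in R^0(T)
\]
for every bundle $\pi\colon E\to T$ over a connected base with closed fiber $W$ and a fiberwise $n$-connected $X$-structure.
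\end{corA}

We also show that for an oriented $4$-manifold $W$ with finite fundamental group, every rational class on $B\Diff^+(W)$ that comes from a stable theory is a polynomial in Miller--Morita--Mumford classes.

\subsubsection*{Positive boundary}
Two things stand between \cite{GRW} and Theorem~\ref{thmA:main}. The first is that handles can only be attached to those components of a bordism that have boundary, so there is no calculus of fractions for $\calH$. Let $\Bord^\partial\subset\Bord$ be the subcategory of bordisms each of whose components has incoming boundary. Let $\calD\subset\Cospan(\TMT)$ be the full subcategory on the image of $\Bord$, and define $\calD^\partial\subset\calD$ analogously.

\begin{thmA}[\ref{thm:pushout}]
There is an equivalence $\calD\simeq\Bord\amalg_{\Bord^\partial}\calD^\partial$ of symmetric monoidal $\infty$-categories.
\end{thmA}

This is related to the positive boundary theorem of \cite{GMTW}, which concerns classifying spaces, and to the result of \cite[\S5.2]{BS} that the values of a field theory on closed manifolds are determined by the other values. The proof is independent of both.

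\subsubsection*{Stable mapping class groups}
The second obstacle is that \cite{GRW} only provides acyclic maps. They kill a large perfect subgroup of each stable mapping class group, and a priori this subgroup could survive in $\Bord[\calH^{-1}]$. We rule this out with the following result, which plays the role that generation by Dehn twists plays for surfaces. Write $W_{g,1}$ for the complement of a disc in $\sharp^g(S^n\times S^n)$.

\begin{thmA}[\ref{thm:mcg}]
Let $W$ be a compact connected $d$-manifold with non-empty boundary and an $n$-connected $X$-structure. After connected sum with sufficiently many copies of $S^n\times S^n$, every commutator in the group of $X$-structured mapping classes of $W$ becomes a product of elements supported in standard copies of $W_{g,1}$.
\end{thmA}

There is no condition on the fundamental group, and dimension four is included.

\subsubsection*{Outlook}
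We do not treat odd dimensions, where stabilization behaves differently, nor tangential structures that are not pulled back from $\BSO$. Surfaces are excluded because Section~\ref{sec:mcg} uses $n\ge2$. Finally, Theorem~\ref{thmA:main} reduces the study of stable theories to homotopy theory, but it does not list the algebras over $\Cospan(\TMT)$ in a given target. It would be interesting to do this for $K(h)$-local spectra.

\subsubsection*{Conventions}
A map is $k$-connected if its fibers are $(k-1)$-connected. For a space $X$ over $\BSO$, an \hldef{$X$-structure} on an oriented manifold is a lift of its stable tangent bundle, and $\Bord^X$ is the resulting $d$-dimensional bordism category. Thus $\Bord=\Bord^B$. As in \cite[\S3.1]{BS}, passing to underlying spaces gives a symmetric monoidal functor $\Bord\to\Cospan(\calS_{/B})$, and for $X\to B$ the category $\Bord^X$ is its pullback along $\Cospan(\calS_{/X})\to\Cospan(\calS_{/B})$. All objects of $\Bord^X$ are dualizable, with bent cylinders as evaluation and coevaluation.

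The spectrum $\MT(X)$ is the Thom spectrum of the negative of the tautological $d$-plane bundle on $X_d$. By \cite{GMTW,Nguyen} there is an equivalence of infinite loop spaces $|\Bord^X|\simeq\Omega^{\infty-1}\MT(X)$. The map $X_d\to X$ is $d$-connected, so a map to $X_d$ is $n$-connected if and only if its composite to $X$ is.

\section{Coevaluations and discs}\label{sec:formal}

In this section we prepare the passage from $\Bord^\partial$ to $\Bord$. We first describe the extensions of a symmetric monoidal functor along an inclusion that supplies missing coevaluations. We then prove two contractibility statements for categories of discs.

\subsection{Adjoining coevaluations}
For a small symmetric monoidal $\infty$-category $\calQ$ we equip $\widehat\calQ=\Fun(\calQ,\calS)$ with Day convolution and write $y_x=\Map_\calQ(x,-)$. A symmetric monoidal functor $Z\colon\calQ\to\calC$ determines a lax symmetric monoidal functor, and hence a commutative algebra,
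\[
O_\calC=\Map_\calC(\unit,Z(-))\in\CAlg(\widehat\calQ).
\]

\begin{prop}\label{prop:extension}
Let $j\colon\calQ\to\calP$ be an essentially surjective symmetric monoidal functor. Suppose that for each $x\in\calQ$ we are given a morphism $e_x\colon x\otimes x^\vee\to\unit$ in $\calQ$ such that $j(e_x)$ is the evaluation of a duality, with coevaluation $c_x\in O_\calP(x^\vee\otimes x)$. Then for every symmetric monoidal $Z\colon\calQ\to\calC$ the map
\[
\Map^\otimes_{\calQ/}(\calP,\calC)\longrightarrow\Map_{\CAlg(\widehat\calQ)}(O_\calP,O_\calC)
\]
is a monomorphism. A map $\varphi$ lies in its image if and only if for each $x$ the endomorphism $(Z(e_x)\otimes\id)\circ(\id\otimes\varphi(c_x))$ of $Z(x)$ is an equivalence.
\end{prop}

\begin{proof}
We may assume that $\calC$ is small. Write $O=O_\calP$. By \cite[\S4.8.5]{HA}, algebra maps $\varphi\colon O\to O_\calC$ are equivalent to colimit preserving symmetric monoidal functors $\Phi\colon\Mod_O(\widehat\calQ)\to\widehat\calC$ under $\widehat\calQ$. The identity of $O$ corresponds to a functor $\Lambda\colon\Mod_O(\widehat\calQ)\to\widehat\calP$. Its right adjoint $U$ lifts the restriction $j^*$ and so preserves colimits. The free modules $M_x=O\otimes y_x$ generate under colimits, and $\Lambda M_x=y_{jx}$. Let $\rho_x\colon M_x\to U\Lambda M_x$ be the unit.

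The morphism $e_x$ gives a copairing $O\to M_x\otimes_OM_{x^\vee}$, and $c_x$ gives a pairing $M_{x^\vee}\otimes_OM_x\to O$. Let $z_x$ and $z'_x$ be the resulting zigzag endomorphisms of $M_x$ and $M_{x^\vee}$. By the triangle identities in $\calP$, the functor $\Lambda$ sends both to identities. There is a natural equivalence
\[
\Hom_O(-,O)\simeq U\Hom(\Lambda(-),\unit).
\]
It identifies $U\Lambda M_x$ with $\Hom_O(M_{x^\vee},O)$, and $\rho_x$ with the adjoint of the pairing. The copairing therefore induces a map $\sigma_x\colon U\Lambda M_x\to M_x$ with
\[
\sigma_x\rho_x\simeq z_x\qquad\text{and}\qquad\rho_x\sigma_x\simeq\Hom_O(z'_x,O)\simeq\id.
\]
Hence a functor inverts $\rho_x$ if and only if it inverts $z_x$.

In particular $\Lambda$ inverts $\rho_x$, so the counit $\Lambda U\to\id$ is an equivalence at each $y_{jx}$. These objects generate $\widehat\calP$ under colimits, so $U$ is fully faithful and $\Lambda$ is a symmetric monoidal localization. Thus $\Phi$ factors through $\Lambda$ in at most one way. It does factor if and only if it inverts all unit maps, and since $U\Lambda$ preserves colimits this holds if and only if it inverts all $z_x$. The image of $z_x$ is the endomorphism in the statement. Finally, a functor $\widehat\calP\to\widehat\calC$ under $\widehat\calQ$ preserves corepresentables because $j$ is essentially surjective. So it is the same as a functor $\calP\to\calC$ under $\calQ$.
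\end{proof}

\subsection{Systems of discs}
The slice $\Bord^X_{\emptyset/}$ is the $\infty$-category of compact $X$-manifolds and embeddings into the interior. For oriented manifolds this is proved in \cite[\S2.2]{BSZ}, and the general case follows by pullback. Let $\Emb^s(U,W)$ be the space of those embeddings in $\Bord^X_{\emptyset/}$ that are surjective on $\pi_0$. This condition says exactly that each component of the complementary bordism has incoming boundary.

\begin{defn}
Let $\Disk^X\subset\Bord^X_{\emptyset/}$ be the subcategory whose objects are finite disjoint unions of discs and whose mapping spaces are $\Emb^s$.
\end{defn}

The first statement is a form of the contractibility of the Ran space, compare \cite[\S5.5.4]{HA}.

\begin{lem}\label{lem:ran}
For every compact $X$-manifold $W$ the space $\colim_{U\in(\Disk^X)^\op}\Emb^s(U,W)$ is contractible.
\end{lem}

\begin{proof}
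The category of disc systems over $W$ does not depend on the $X$-structure, and it is a product over the components of $W$. So we may forget the structure and assume that $W$ is connected. We may also replace closed discs by open ones.

Let $P$ be the poset of open subsets $G$ of the interior of $W$ that are non-empty finite disjoint unions of copies of $\bbR^d$, ordered by $\pi_0$-surjective inclusions. Given a non-empty finite subset of the interior, the $G$ that contain it and meet it in every component form a cofiltered poset. We may therefore apply the Seifert--van Kampen theorem \cite[Theorem A.3.1]{HA} twice.

Applied to ordered configuration spaces, it shows that $\colim_{G\in P}\Emb^s(U,G)\simeq\Emb^s(U,W)$ for all $U$. The presheaves $\Emb^s(-,G)$ are representable, so the space in the statement is $|P|$. Applied to the Ran space of the interior of $W$ and its open subsets $\prod_i\mathrm{Ran}(G_i)$, where $G_i$ are the components of $G$, it shows that $|P|$ is equivalent to this Ran space. Here we use that Ran spaces of connected manifolds are weakly contractible \cite[Theorem 5.5.1.6]{HA}, which also finishes the proof.
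\end{proof}

The second statement is an analogue for homotopy types. We adapt the idempotent multiplication argument of Beilinson--Drinfeld \cite[\S3.4.1]{BD}.

\begin{lem}\label{lem:abstract-ran}
Suppose that $X$ has finitely many components. Then the full subcategory $J\subset\Disk^X$ on those $U$ for which $U\to X$ is surjective on $\pi_0$ is weakly contractible.
\end{lem}

\begin{proof}
Since $J$ is a product over the components of $X$, we may assume that $X$ is connected. Then $J$ consists of the non-empty disc systems. Each of them embeds into a single disc, so $Y=|J|$ is connected. Disjoint union gives a homotopy commutative and homotopy associative map $\mu\colon Y\times Y\to Y$.

Let $J'$ be the $\infty$-category of embeddings $U_1\sqcup U_2\to U$ of objects of $J$ that are $\pi_0$-surjective on both $U_1$ and $U_2$. Let $q_1,q_2,p\colon J'\to J$ be the three projections. The functor $p$ is a cocartesian fibration. The classifying space of its fiber over $U$ is the colimit, over $U_1$ and $U_2$, of the space of such embeddings. The complement of $U_1$ has the same components as $U$ because $d\ge2$. So applying Lemma~\ref{lem:ran} first to this complement and then to $U$ shows that the fibers are weakly contractible. Hence $|p|$ is an equivalence. There are natural transformations to $p$ from each of $q_1$, $q_2$ and $q_1\sqcup q_2$. It follows that $\mu\circ\Delta\simeq\id_Y$.

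On $\pi_1$ we can write $\mu_*(g,h)=a(g)b(h)$. The images of $a$ and $b$ commute, are conjugate to each other, and generate the group. So the image of $a$ is normal, it equals the image of $b$, and $\pi_1Y$ is abelian. On the lowest non-zero reduced homology group, if there is one, $\mu$ is given by $(g,h)\mapsto a(g)+a(h)$. Associativity gives $a^2=a$ and idempotency gives $2a=\id$, which is only possible on the zero group. Thus $Y$ is contractible.
\end{proof}

\section{Decorated cospans of tangential types}\label{sec:cospans}

In this section we construct the functor $\Bord\to\Cospan(\TMT)$ and show that its image is obtained by base change from the positive boundary subcategories.

\subsection{Construction and first properties}
Let $\tau$ be the $(n-1)$-truncation functor of $\calS_{/B}$. Thus $\calT$ consists of the objects $\tau K$ for finite complexes $K$ over $B$. We may take $K$ to have dimension at most $n$, and maps from such a complex to $\tau K'$ lift to $K'$. It follows that $\calT$ has finite colimits, which are computed by applying $\tau$ to colimits of spaces. We obtain a symmetric monoidal functor $\Bord\to\Cospan(\calT)$.

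We decorate these cospans, in the spirit of \cite{Fong}, in a universal way. Let $\Tw(\calC)$ be the twisted arrow category, with a morphism from $g$ to $h\circ g\circ f$. By \cite[\S2]{HHLN}, a functor $\calC\to\Cospan(\mathcal X)$ is the same as a functor $\Tw(\calC)\to\mathcal X$ that sends each of the squares formed by $g$, $gf$, $hg$ and $hgf$ to a pushout. The latter functor records the apex of the cospan.

\begin{const}\label{const:F}
Factor the apex functor $W\mapsto\tau W$ as an initial functor followed by a left fibration:
\[
\Tw(\Bord)\longrightarrow\TMT\longrightarrow\calT.
\]
The fiber of the left fibration over $X$ is
\[
|\Tw(\Bord)\times_\calT\calT_{/X}|\simeq|\Tw(\Bord^X)|\simeq|\Bord^X|\simeq\Omega^{\infty-1}\MT(X),
\]
so this agrees with the description of $\TMT$ in the introduction. The factorization commutes with finite products, so all three categories and both functors are symmetric monoidal. Left fibrations create pushouts. Hence $\TMT$ has pushouts, its tensor product $\TMT\times\TMT\to\TMT$ preserves them, and the first functor corresponds to a symmetric monoidal functor
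\[
F\colon\Bord\longrightarrow\Cospan(\TMT).
\]
We let $\calD\subset\Cospan(\TMT)$ be the full subcategory on the objects $FM$.
\end{const}

\begin{obs}
For $X=X_1\sqcup X_2$ we have $\Bord^X\simeq\Bord^{X_1}\times\Bord^{X_2}$. So $\pi_0\colon\TMT\to\mathrm{Fin}$ is equifibered in the sense of \cite{BS}, and so is the induced functor on cospans. By \cite[\S3.2]{BS}, $\Cospan(\TMT)$ is therefore an $\infty$-properad and $F$ is a map of $\infty$-properads.
\end{obs}

For closed $X$-manifolds $M$ and $N$, let $\calN^X(M,N)\subset\Map_{\Bord^X}(M,N)$ be the space of bordisms whose map to $X$ is $n$-connected.

\begin{lem}\label{lem:fibers}
Consider $\Map_\Bord(M,N)\to\Map_\calD(FM,FN)$ as a map over $\Map_{\Cospan(\calT)}(\tau M,\tau N)$. On the fibers over a cospan $\tau M\to X\leftarrow\tau N$ it is the canonical map
\[
\calN^X(M,N)\longrightarrow\Omega_{M,N}|\Bord^X|
\]
to the space of paths from $M$ to $N$.
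\end{lem}

\begin{proof}
An equivalence $\tau W\simeq X$ under $M\sqcup N$ is the same as an $n$-connected $X$-structure on $W$ extending those on $M$ and $N$. A lift of the cospan to $\TMT$ with feet $FM$ and $FN$ is a point of $|\Bord^X|$ with paths to $M$ and $N$. For a bordism $W$ these paths form the zigzag $\id_M\to W\leftarrow\id_N$ in $\Tw(\Bord^X)$, which corresponds to the path given by $W$ in $|\Bord^X|$.
\end{proof}

\begin{lem}\label{lem:retract}
Every object of $\Cospan(\TMT)$ is a retract of an object of $\calD$.
\end{lem}

\begin{proof}
Given $(X,\xi)$, represent $\xi$ by a closed $(2n-1)$-manifold $M$ with an $X$-structure. Since $X$ has a finite $n$-skeleton, surgery below the middle dimension \cite[Chapter 1]{Wall} makes $M\to X$ an $(n-1)$-connected map. This gives a morphism $FM\to(X,\xi)$ in $\TMT$, and thus morphisms in both directions in the cospan category. Their composite on $(X,\xi)$ has apex $\tau(X\amalg_MX)$. The fold map $X\amalg_MX\to X$ is a retraction of an $(n-1)$-connected map and hence $n$-connected. So the composite is the identity.
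\end{proof}

\subsection{Handles}
An embedded $S^n\times D^n$ in an $X$-manifold is a \hldef{standard sphere} if its structure extends over $\bbR^d$ along the standard embedding. A copy of $W_{1,1}$ is \hldef{standard} if it is the plumbing of two standard spheres. A copy of $W_{g,1}$ is standard if it is a boundary connected sum of such. Up to reparametrization, these are the admissible structures of \cite[\S1.1, \S2.2]{GRW}.

\begin{defn}\label{defn:handle}
A \hldef{handle} is a bordism $M\to M'$ of the form $(M\times I)\,\natural\,W_{1,1}$ with $W_{1,1}$ standard.
\end{defn}

We will use the following model. Let $\Sigma=S^{n-1}\times D^{n+1}$ be embedded in the ball $D=D^d$ in the standard way, so that $D$ is obtained from $\Sigma$ by attaching an $n$-handle and a collar. Let $H$ be the result of surgery on $\Sigma$, with the stable framing coming from the trace in $\bbR^{d+1}$. This is a standard $W_{1,1}$ with $\partial H=\partial D$. Replacing a ball in $M\times I$ by $H$ produces a handle $M\to M$.

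\begin{lem}\label{lem:criterion}
A symmetric monoidal functor $Z\colon\Bord\to\calC$ is stable if and only if it inverts the handles on the spheres $\partial D$, one for each component of $B$. The functor $F$ is stable.
\end{lem}

\begin{proof}
The standard structure on $W_{1,1}$ is unique up to homotopy \cite[\S2.2]{GRW}. So, up to composition with an invertible cylinder, every handle is obtained from $M\times I$ by replacing a ball with $H$. In the homotopy category $\partial D$ is an algebra and $M$ is a module over it. The handle is the action of the element $H\colon\emptyset\to\partial D$. If the handle on $\partial D$ itself is inverted, then this element becomes a unit, and so all handles are inverted.

As a space over $B$, a handle is obtained from either end by wedging on two $n$-spheres that map trivially to $B$. This does not change $\tau$. So both legs of the associated cospan are equivalences in $\calT$, and hence in $\TMT$.
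\end{proof}

\subsection{Positive boundary}
Let $\Bord^\partial\subset\Bord$ and $\calD^\partial\subset\calD$ be the wide symmetric monoidal subcategories of those morphisms for which the map from the source to the apex is surjective on $\pi_0$. They contain the handles and the evaluation maps $M\sqcup M^\vee\to\emptyset$.

\begin{thm}\label{thm:pushout}
The following square is a pushout of symmetric monoidal $\infty$-categories:
\[
\begin{tikzcd}
\Bord^\partial\ar[r]\ar[d,"F"'] & \Bord\ar[d,"F"]\\
\calD^\partial\ar[r] & \calD.
\end{tikzcd}
\]
\end{thm}

\begin{proof}
Consider the commutative algebras $O_\Bord\in\Fun(\Bord^\partial,\calS)$ and $O_\calD\in\Fun(\calD^\partial,\calS)$. We claim that the canonical algebra map $F_!O_\Bord\to O_\calD$ is an equivalence.

Composing with disc systems gives a map
\[
\colim_{U\in(\Disk^B)^\op}\Map_{\Bord^\partial}(\partial U,N)\longrightarrow\Map_\Bord(\emptyset,N).
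\]
Its fiber over $W$ is the colimit of $\Emb^s(U,W)$, which is contractible by Lemma~\ref{lem:ran}. Thus $O_\Bord\simeq\colim_Uy_{\partial U}$, and the claim says that
\[
\beta\colon\colim_{U\in(\Disk^B)^\op}\Map_{\calD^\partial}(F\partial U,x)\longrightarrow\Map_\calD(\unit,x)
\]
is an equivalence for all $x\in\calD$.

Fix a point $w$ of the target, with apex $(X,\xi)$. Taking the apex is a functor $\calD_{\unit/}\to\calT$. It gives a map, natural in $U$,
\[
\Map_{\calD_{\unit/}}(FU,w)\longrightarrow\Map_\calT(\tau U,X)\simeq\Map_{/B}(U,X).
\]
This map is an equivalence. Indeed, $\tau\partial U\simeq\tau U$, so $FU$ is a cospan whose backward leg is an equivalence. The source is therefore the space of maps $F\partial U\to(X,\xi)$ in $\TMT_{\unit/}$, and $\TMT_{\unit/}\simeq\calT_{\emptyset/}=\calT$ because $\TMT\to\calT$ is a left fibration. Morphisms of $\calD^\partial$ correspond to the $\pi_0$-surjective maps $U\to X$. So the fiber of $\beta$ over $w$ is the classifying space of the category $J$ of Lemma~\ref{lem:abstract-ran}, and the claim follows.

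Now let $Z\colon\calD^\partial\to\calC$ be symmetric monoidal. We apply Proposition~\ref{prop:extension} to both rows of the square, using the evaluation maps $e_M$ and $F(e_M)$. Extensions of $Z$ to $\calD$ are the algebra maps $O_\calD\to O_\calC$ that satisfy the condition for all $F(c_M)$. Extensions of $Z\circ F$ to $\Bord$ are the algebra maps $O_\Bord\to F^*O_\calC$ that satisfy the condition for all $c_M$. By the claim these spaces agree. Hence the square becomes cartesian after mapping into $\calC$.
\end{proof}

\section{Stable mapping class groups}\label{sec:mcg}

In this section we prove that stable mapping class groups are abelian modulo elements supported in copies of $W_{g,1}$. The idea is to place two given mapping classes on the outer copies of a triple $V\cup\overline V\cup V$, where they commute. The comparison of spanning discs that we use for this is modelled on the resolutions by cocores in \cite{GRW}.

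Throughout, $X$ is a connected space over $\BSO$. We fix a point in its fiber, so that stably framed manifolds such as $D$ and $H$ inherit $X$-structures. An \hldef{$X$-embedding} is an embedding together with a homotopy between the two $X$-structures. We work in the fundamental groupoid of the moduli space of compact $X$-manifolds $W$ with a fixed non-empty boundary and with $W\to X$ $n$-connected. Its morphisms are isotopy classes of $X$-diffeomorphisms relative to the boundary. We write $\Gamma(W)$ for the automorphism group of $W$.

\subsection{Stabilization and negligible elements}

\begin{lem}\label{lem:position}
\begin{enumerate}[(1)]
\item For all $m$, the space of $m$-tuples of disjoint $X$-embeddings $D\to W$ is simply connected.
\item Let $K\subset W$ be obtained from a collar of $\partial W$ by adding handles of index less than $n$. Then every element of $\Gamma(W)$ has a representative supported in the complement of $K$.
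\end{enumerate}
\end{lem}

\begin{proof}
The space of $X$-embeddings $D\to W$ is the fiber of $W\to X_d$, which is $(n-1)$-connected. Since $n\ge2$ this proves (1) for $m=1$. The general case follows by general position, as $d\ge4$.

By Smale--Hirsch theory, $X$-immersions $K\to W$ relative to the collar are equivalent to relative lifts of $K\to X_d$ along $W\to X_d$. The space of these is connected by obstruction theory. As $2(n-1)+2\le d$, general position shows that the space of $X$-embeddings is connected too. This space is the fiber of the map of moduli spaces that glues on $K$. So that map is surjective on $\pi_1$, which is (2).
\end{proof}

For an $X$-embedding $e\colon D\to W$, let $W_e$ be obtained by replacing $e(D)$ with $H$. Fix a ball $e_0$ in a collar of the boundary. This defines the \hldef{stabilization functor} $s$, with $sW=W_{e_0}$. By Lemma~\ref{lem:position}(1) there is a canonical isomorphism $\iota_e\colon W_e\to sW$, induced by any isotopy from $e$ to $e_0$. It is natural: if $\gamma\in\Gamma(W)$ induces $\gamma_e\colon W_e\to W_{\gamma e}$, then
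\begin{equation}\label{eq:natural}
\iota_{\gamma e}\circ\gamma_e=s(\gamma)\circ\iota_e.
\end{equation}

\begin{defn}
An element of $\Gamma(W)$ is \hldef{local} if it has a representative supported in a standard $W_{g,1}\subset W$. It is \hldef{negligible} if its image under some $s^k$ is a product of local elements. We write $\gamma\equiv\gamma'$ if $\gamma'\gamma^{-1}$ is negligible.
\end{defn}

Local elements are preserved by conjugation and by $s$. So the negligible elements form a normal subgroup, and $\gamma$ is negligible if and only if $s(\gamma)$ is.

\subsection{Trivial surgeries}
Fix an $X$-embedding $\Sigma\to W$ and let $W^\Sigma$ be the result of surgery on it. A \hldef{spanning disc} is an extension to an $X$-embedding $\delta\colon D\to W$. It gives an isomorphism
\[
\psi_\delta\colon W^\Sigma=W_\delta\xrightarrow{\ \iota_\delta\ }sW.
\]

\begin{prop}\label{prop:discs}
For any two spanning discs $\delta$ and $\delta'$, the element $\psi_{\delta'}\psi_\delta^{-1}$ is negligible.
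\end{prop}

\begin{proof}
Choose an isotopy that shrinks $D$ within itself to a small ball $e\subset\Sigma$. We may compute $\iota_\delta$ by first following this isotopy inside $\delta(D)$, and likewise for $\delta'$. So $\psi_{\delta'}\psi_\delta^{-1}$ is conjugate to an element $\ell(\delta,\delta')\in\Gamma(W_e)$ supported in $\delta(D)\cup\delta'(D)$, with $e$ replaced by $H$. This element only depends on the isotopy classes of the discs relative to $\Sigma$, and it satisfies
\[
\ell(\delta,\delta'')=\ell(\delta',\delta'')\,\ell(\delta,\delta').
\]
Inserting a copy of $H$ into $W$ away from both discs replaces $\ell$ by a conjugate of $s(\ell)$. We may therefore use as many \emph{fresh pairs} as we like, that is, standard spheres $a$ and $b$ that meet transversely in one point and are disjoint from everything chosen before.

Relative to $\Sigma$, the ball $D$ can be isotoped into a thin neighbourhood of the union of $\Sigma$ with any parallel copy of the core of its $n$-handle. So we can think of a spanning disc as a framed $n$-disc bounded by one of a family of parallel spheres in $\partial\Sigma$, and we can replace it by a parallel copy. The connected sum of a spanning disc with a disjoint standard sphere is again a spanning disc, since the normal framing and the null-homotopy of the $X$-structure extend over the sum. We distinguish three cases.

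\emph{Case 1: the discs are disjoint, and there is a standard sphere $b$ that misses $\Sigma$ and $\delta$ and meets $\delta'$ transversely in one point.} The union of $\Sigma$ and the two thickened discs is a copy of $S^n\times D^n$. It is a standard sphere, because $\delta$ and $\delta'$ together give an $X$-embedding of the corresponding subset of $D$. Plumbing it with $b$ gives a standard $W_{1,1}$ containing both discs. Thus $\ell(\delta,\delta')$ is supported in a standard $W_{2,1}$ and is local.

\emph{Case 2: the discs are disjoint.} Take a fresh pair $(a,b)$. Let $\delta''$ be the connected sum of $a$ with a parallel copy of $\delta$, along a thin tube that avoids $\delta$, $\delta'$ and $b$. Then $(\delta,\delta'')$ and $(\delta',\delta'')$ both fall under Case 1.

\emph{Case 3: the general case.} Make the discs transverse, with disjoint boundaries. Take a fresh pair $(a,b)$ and let $\delta_1$ be the connected sum of $a$ with a parallel copy of $\delta$, as before. It is disjoint from $\delta$ and meets $b$ once. A parallel copy of $\delta'$ meets $\delta_1$ in finitely many points. We remove these by the Norman trick \cite{Norman}, tubing into disjoint parallel copies of $b$ along disjoint arcs in $\delta_1$. Since $n\ge2$, the arcs can be chosen to avoid the points of $\delta'\cap\delta_1$. The resulting spanning disc $\delta_2$ is then disjoint from both $\delta_1$ and $\delta'$. Now Case 2 applies to $(\delta,\delta_1)$, $(\delta_1,\delta_2)$ and $(\delta_2,\delta')$.
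\end{proof}

\begin{cor}\label{cor:surgery}
Let $\gamma\in\Gamma(W)$ be represented by an $X$-diffeomorphism supported away from $\Sigma$, and let $\gamma^\Sigma\in\Gamma(W^\Sigma)$ be the induced element. Then $\psi_\delta\,\gamma^\Sigma\,\psi_\delta^{-1}\equiv s(\gamma)$ for every spanning disc $\delta$.
\end{cor}

\begin{proof}
The composite $\gamma\delta$ is another spanning disc, and \eqref{eq:natural} gives $\psi_{\gamma\delta}\,\gamma^\Sigma=s(\gamma)\,\psi_\delta$. Now apply Proposition~\ref{prop:discs}.
\end{proof}

\subsection{Commutators}

\begin{thm}\label{thm:mcg}
Every commutator in $\Gamma(W)$ is negligible.
\end{thm}

\begin{proof}
Let $\gamma,\gamma'\in\Gamma(W)$. Choose a handle decomposition relative to the boundary, ordered by index, and write
\[
W=W_-\cup(Q\times I)\cup V\cup(P\times I)\cup W_+.
\]
Here $W_-$ contains the handles of index less than $n$, the bordism $V\colon Q\to P$ consists of the $m$ handles of index $n$, and $W_+$ contains the rest. Read backwards, $W_+$ has only handles of index less than $n$. So by Lemma~\ref{lem:position}(2) we may assume that $\gamma$ and $\gamma'$ are supported in $V$.

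Let $\Sigma_1,\dots,\Sigma_m\subset P\times I$ be tubes around the belt spheres of the $n$-handles. The cocores provide spanning discs $\delta_i$ for them. Similarly, let $\Sigma'_1,\dots,\Sigma'_m\subset Q\times I$ be tubes around the attaching spheres, with the cores as spanning discs $\delta'_i$. Both $\delta_i$ and $\delta'_i$ lie in the ball $D_i$ obtained by extending the $i$th handle through the two cylinders. We make them into $X$-embeddings using one trivialization of the $X$-structure on $D_i$.

Let $\overline V\colon P\to Q$ be the reverse of $V$. Surgery on all the $\Sigma_i$ has trace $V\times I$ and turns $P\times I$ into $\overline V\cup V$. The analogous statement holds for the $\Sigma'_i$. The results are therefore
\begin{align*}
W^{\Sigma}&=W_-\cup(Q\times I)\cup V\cup\overline V\cup V\cup W_+,\\
W^{\Sigma'}&=W_-\cup V\cup\overline V\cup V\cup(P\times I)\cup W_+.
\end{align*}
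Let $\kappa\colon W^\Sigma\to W^{\Sigma'}$ be the isomorphism that absorbs one cylinder and inserts the other. The element $\gamma^\Sigma$ is supported in the first copy of $V$, and $(\gamma')^{\Sigma'}$ is supported in the last. So $\kappa\gamma^\Sigma\kappa^{-1}$ commutes with $(\gamma')^{\Sigma'}$.

Performing the surgeries one at a time and applying Corollary~\ref{cor:surgery} at each step, we obtain
\[
\psi\,\gamma^\Sigma\,\psi^{-1}\equiv s^m(\gamma)\qquad\text{and}\qquad\psi'\,(\gamma')^{\Sigma'}\,(\psi')^{-1}\equiv s^m(\gamma').
\]
Here $\psi\colon W^\Sigma\to s^mW$ and $\psi'\colon W^{\Sigma'}\to s^mW$ are induced by isotopies that move the tuples of balls $(\delta_i)$ and $(\delta'_i)$ into the collar of $\partial W$.

It remains to show that $\psi'\kappa\psi^{-1}$ is negligible. Outside the balls $D_i$, the region between $W_-$ and $W_+$ is a product. So $\kappa$ can be taken to be the identity outside slight enlargements of the $D_i$. By Lemma~\ref{lem:position}(1) we may compute $\psi$ and $\psi'$ by first moving $\delta_i$ and $\delta'_i$ to a common ball inside $D_i$. Hence $\psi'\kappa\psi^{-1}$ is conjugate to a product of $m$ elements, the $i$th of which is supported in $D_i$ with this ball replaced by $H$. These elements are local.
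\end{proof}

The theorem will be used in the following form.

\begin{cor}\label{cor:nilpotent}
Let $Z\colon\Bord^\partial\to\calC$ be any functor that inverts handles, and let $\tau M\to Y\leftarrow\tau N$ be a cospan in $\calT$ whose left leg is surjective on $\pi_0$. Then for every base point $W$ the image of
\[
\pi_1(\calN^Y(M,N),W)\longrightarrow\Pi:=\pi_1(\Map_\calC(ZM,ZN),ZW)
\]
is nilpotent of class at most two.
\end{cor}

\begin{proof}
The source is the product of the groups $\Gamma(W_c)$ over the components $W_c$ of $W$. Each $W_c$ has incoming boundary, so we can realize $s$ as precomposition with a handle, which induces an isomorphism on $\Pi$. By Theorem~\ref{thm:mcg} it suffices to show that local elements have central image.

Suppose that $\gamma$ is supported in a standard $W_{g,1}$. Joining this to $M$ by an arc gives a factorization $W\simeq W'\circ h$, where $h\colon M\to M'$ is a composite of handles and $\gamma$ comes from a loop at $h$. Consider the composition map
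\[
\Map_\calC(ZM,ZM')\times\Map_\calC(ZM',ZN)\longrightarrow\Map_\calC(ZM,ZN).
\]
Since $Z(h)$ is invertible, the fundamental group of the second factor surjects onto $\Pi$. So the image of the fundamental group of the first factor is central.
\end{proof}

\section{The localization}\label{sec:localization}

In this section we show that $\Bord^\partial\to\calD^\partial$ is the localization at the handles, and we deduce the results stated in the introduction.

\subsection{Proof of the main theorem}
Recall that a map is \hldef{acyclic} if its fibers have the integral homology of a point. If $f\colon Y\to Y'$ is acyclic, then $\Map(Y',T)\to\Map(Y,T)$ is a monomorphism for every space $T$. Its image consists of the maps that kill the kernel of $\pi_1(f)$ at every base point \cite{HH}.

We need the following result. It is stated in loc.\ cit.\ for null-bordisms of $M^\vee\sqcup N$, which is equivalent by duality.

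\begin{thm}[{Galatius--Randal-Williams \cite[Theorem 1.5]{GRW}}]\label{thm:GRW}
Let $X$ be connected, let $h\colon M\to M$ be a handle in $\Bord^X$, and suppose that $\calN^X(M,N)$ is non-empty. Then the canonical map
\[
\colim\big(\calN^X(M,N)\xrightarrow{-\circ h}\calN^X(M,N)\xrightarrow{-\circ h}\cdots\big)\longrightarrow\Omega_{M,N}|\Bord^X|
\]
is acyclic.
\end{thm}

Let $M\in\Bord$ have $k$ components, and let $h_1,\dots,h_k\colon M\to M$ be obtained by inserting $H$ into the corresponding components of $M\times I$. These handles commute, and we define the \hldef{telescope}
\[
\Tel_M=\colim_{\mathbb N^k}\Map_{\Bord^\partial}(M,-)\in\Fun(\Bord^\partial,\calS).
\]
Since $F$ inverts handles, there is a canonical map $\Tel_M\to F^*y_{FM}$.

\begin{lem}\label{lem:acyclic}
For all $N$ the map $\Tel_M(N)\to\Map_{\calD^\partial}(FM,FN)$ is acyclic.
\end{lem}

\begin{proof}
The $h_i$ act by equivalences on the space of cospans from $\tau M$ to $\tau N$. So it suffices to compare the fibers over such a cospan, with apex $X$ and $\pi_0$-surjective left leg. As $\tau M\simeq\tau h_i$, the $X$-structure on $M$ extends uniquely over $h_i$. The extension is again obtained by inserting $H$ into a cylinder. By Lemma~\ref{lem:fibers}, the map on fibers is the product over the components $X_c$ of $X$ of the maps
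\[
\colim\calN^{X_c}(M_c,N_c)\longrightarrow\Omega_{M_c,N_c}|\Bord^{X_c}|.
\]
Here $M_c\neq\emptyset$, and the colimit is formed with the handles on $M_c$.

If the target is empty there is nothing to show. Otherwise there is an $X_c$-bordism from $M_c$ to $N_c$. Since $X_c$ has a finite $n$-skeleton, surgery below the middle dimension makes its structure map $n$-connected. So Theorem~\ref{thm:GRW} applies to any one of the handles on $M_c$. Filtered colimits and finite products of acyclic maps are acyclic, which completes the proof.
\end{proof}

\begin{prop}\label{prop:positive}
The functor $F\colon\Bord^\partial\to\calD^\partial$ is the localization at the handles.
\end{prop}

\begin{proof}
Let $G\colon\Bord^\partial\to\calS$ invert handles. We claim that the map
\[
\Nat(F^*y_{FM},G)\longrightarrow\Nat(\Tel_M,G)\simeq G(M)
\]
is an equivalence. Spaces of natural transformations are limits of mapping spaces. So by Lemma~\ref{lem:acyclic} this map is a monomorphism, and a transformation $\varphi$ lies in its image if each $\varphi_N$ kills the kernel of $\pi_1\Tel_M(N)\to\pi_1\Map_{\calD^\partial}(FM,FN)$.

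This kernel is the image of the fundamental group of an acyclic fiber, which is a perfect group. That fiber maps to $\Tel_M(N)$ through a telescope of spaces $\calN^X(M,N)$. The map $\varphi_N$ factors through $\Map(G(M),G(N))$, so by Corollary~\ref{cor:nilpotent} the fundamental group of this telescope has nilpotent image under $\varphi_N$. Perfect subgroups of nilpotent groups are trivial, and the claim follows.

The claim says that the counit $F^*F_*G\to G$ is an equivalence whenever $G$ inverts handles. Every functor $F^*G'$ inverts handles, and $F^*$ is conservative because $F$ is essentially surjective. By the triangle identity the unit $G'\to F_*F^*G'$ is therefore an equivalence as well. So $F^*$ identifies $\Fun(\calD^\partial,\calS)$ with the full subcategory of functors that invert handles. The same statement for an arbitrary target $\calC$ follows by embedding $\calC$ into its presheaf category, again using that $F$ is essentially surjective.
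\end{proof}

\begin{thm}\label{thm:main}
The functor $F$ induces an equivalence of symmetric monoidal $\infty$-categories $\Bord[\calH^{-1}]\simeq\calD$. For every idempotent complete symmetric monoidal $\infty$-category $\calC$, restriction along $F$ identifies $\Fun^\otimes(\Cospan(\TMT),\calC)$ with the space of stable theories $\Bord\to\calC$.
\end{thm}

\begin{proof}
Handles are closed under disjoint union with identities. So in both $\Bord^\partial$ and $\Bord$ the localization at $\calH$ is also the symmetric monoidal localization \cite[Proposition 4.1.7.4]{HA}. By Theorem~\ref{thm:pushout} and Proposition~\ref{prop:positive},
\[
\calD\simeq\Bord\amalg_{\Bord^\partial}\calD^\partial\simeq\Bord\amalg_{\Bord^\partial}\Bord^\partial[\calH^{-1}]\simeq\Bord[\calH^{-1}].
\]
By Lemma~\ref{lem:retract} the inclusion $\calD\subset\Cospan(\TMT)$ becomes an equivalence after idempotent completion, which gives the second statement.
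\end{proof}

\subsection{The structure of stable theories}
The equivalence $\calT\simeq\TMT_{\unit/}$ gives a section $\calT\to\TMT$, which we write as $X\mapsto(X,0)$. It is symmetric monoidal and preserves pushouts. So every stable theory $Z$ with idempotent complete target has an \hldef{untwisted part}
\[
\Cospan(\calT)\longrightarrow\Cospan(\TMT)\xrightarrow{\ Z\ }\calC,\qquad X\longmapsto A_X.
\]
Since $\Cospan(\calT)$ receives functors from the bordism categories of all dimensions, the untwisted part defines a field theory in every dimension.

\begin{cor}\label{cor:structure}
Let $Z\colon\Bord\to\calC$ be stable, with $\calC$ idempotent complete.
\begin{enumerate}[(1)]
\item The objects $A_X$ are $\bbE_\infty$-algebras, functorially in $X\in\calT$, and come with maps $\varepsilon_X\colon A_X\to\unit$. If $U$ is a compact $d$-manifold built from handles of index less than $n$, then $A_{\tau U}\simeq Z(\partial U)$.
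\item There are maps of $\bbE_\infty$-monoids $u_X\colon\Omega^\infty\MT(X)\to\Map_\calC(\unit,A_X)$, natural in $X$, such that the restriction of $Z$ to $\calN^X(\emptyset,\emptyset)$ is the composite
\[
\calN^X(\emptyset,\emptyset)\longrightarrow\Omega^\infty\MT(X)\xrightarrow{\ u_X\ }\Map_\calC(\unit,A_X)\xrightarrow{\ \varepsilon_X\ }\Map_\calC(\unit,\unit).
\]
\end{enumerate}
\end{cor}

\begin{proof}
The monoidal structure on $\calT$ is the coproduct, so every object is canonically a commutative algebra. Let $\varepsilon_X$ be the value on the cospan $X=X\leftarrow\emptyset$. For $U$ as in (1) the inclusion $\partial U\to U$ is $n$-connected, so the null-bordism $U$ identifies $F(\partial U)$ with $(\tau U,0)$.

The space of maps $\unit\to(X,0)$ in $\TMT$ is $\Omega|\Bord^X|\simeq\Omega^\infty\MT(X)$. The algebra structure on $(X,0)$ induces on it the monoid structure given by disjoint union. Applying $Z$ to these maps defines $u_X$. By Lemma~\ref{lem:fibers}, $F$ sends a point of $\calN^X(\emptyset,\emptyset)$ to the cospan $\unit\to(X,0)\leftarrow\unit$ whose left leg is the associated loop and whose right leg is the constant loop. This cospan is the composite of its two legs, which proves (2).
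\end{proof}

\begin{cor}\label{cor:rational}
Let $R$ be an $\bbE_\infty$-algebra over $\bbQ$ and let $Z\colon\Bord\to\Mod_R$ be stable.
\begin{enumerate}[(1)]
\item For each $X\in\calT$ there is a class $a_X\in(\tau_{\ge1}A_X)^d(X_d)$ with the following property. If $\pi\colon E\to T$ is a bundle over a connected base with closed fiber $W$ and a fiberwise $n$-connected $X$-structure, then
\[
Z(E)=\varepsilon_X\big(u_X[W]\cdot\exp(\pi_!a_X)\big)\in R^0(T).
\]
\item Let $B=\BSO$ and let $W$ be a closed connected manifold for which $\tau W\to\BSO$ has $\pi$-finite fibers, for example a $4$-manifold with finite fundamental group. Then the class $Z(W)\in R^0(B\Diff^+(W))$ is pulled back from $\Omega^\infty\MT(\BSO)$. That is, its homogeneous components are polynomials in Miller--Morita--Mumford classes.
\end{enumerate}
\end{cor}

\begin{proof}
Write $A=A_X$. The source of $u_X$ is grouplike, so $u_X$ is a map of spectra $\tau_{\ge0}\MT(X)\to\mathrm{gl}_1A$. Since $A$ is rational, the exponential is an equivalence $\tau_{\ge1}A\simeq\tau_{\ge1}\mathrm{gl}_1A$. So $u_X$ restricts to a map $\tau_{\ge1}\MT(X)\to\tau_{\ge1}A$. As rational spectra split, this extends to $\MT(X)$, and we let $a_X$ be the class that corresponds to the extension under the Thom isomorphism. Then $u_X\cdot\exp(-a_X)$ factors through $\pi_0\MT(X)$. The pullback of $a_X$ along the Pontryagin--Thom map of $\pi$ is the fiber integral $\pi_!a_X$, so (1) follows from Corollary~\ref{cor:structure}.

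For (2) let $X=\tau W$. By Theorem~\ref{thm:main} and Lemma~\ref{lem:fibers}, the class is pulled back from a component of $(\Omega^\infty\MT(X))_{h\Aut_{\BSO}(X)}$. The fiber of $X\to\BSO$ is connected and $\pi$-finite, so $\MT(X)\to\MT(\BSO)$ is a rational equivalence. The group $\Aut_{\BSO}(X)$ is also $\pi$-finite, because $X$ is the truncation of a finite complex. So this component maps to the corresponding component of $\Omega^\infty\MT(\BSO)$ by a rational homology equivalence. The rational cohomology of the latter is the polynomial algebra on the Miller--Morita--Mumford classes.
\end{proof}

\end{document}
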